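# Pinned distances over arbitrary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a set of $N$ points in the plane over a field, not contained in an isotropic line. In characteristic zero, we show that some point of $A$ determines at least $N\exp(-C\sqrt{\log N})$ distances. This is new even in the Euclidean plane. In odd characteristic $p$, for $N\le p$, we show that some point determines $\gg N^{5/6}/\log N$ distances.

## 1. Introduction

Let $\mathbb F$ be a field of characteristic different from $2$, and put $\|x\|=x_1^2+x_2^2$. For $A\subset\mathbb F^2$ with $|A|=N\ge2$, let
$$\Delta_{\rm pin}(A)=\max_{a\in A}|\{\|a-b\|:b\in A\}|.$$
A line is *isotropic* if all distances on it vanish. The bounds below assume that $A$ is not contained in such a line. All implied constants are absolute.

### Previous results

Lund and Petridis [LP] proved $\Delta_{\rm pin}(A)\gg N^{20/37}$, assuming $N\le p^{8/5}$ in characteristic $p$. Murphy, Petridis, Pham, Rudnev and Stevens [MPPRS] raised the exponent to $2/3$ for $N\le p^{4/3}$. They also proved $\Delta_{\rm pin}(A)\gg p$ when $\mathbb F=\mathbb F_p$ and $N\ge p^{5/4}$.

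An observation of Pham, recorded in [Le], uses Lewko's incidence theorem [Lew] to obtain $\gg N^{4/5}$ distinct distances for $N\le p^{5/4}$. We treat $4/5$ as the exponent to beat for the pinned problem too. Pham, Shen, Tran and Xue [PSTX] obtained $\gg N/\log^2N$ distances for $N\le p$, but without a pin.

Over $\mathbb R$, Erdős conjectured $\Delta_{\rm pin}(A)\gg N/\sqrt{\log N}$. The exponent $0.8641\ldots$ of Katz and Tardos [KT] was recently superseded by OpenAI [O]: for each fixed $\varepsilon>0$, all but $o(N)$ points determine at least $N^{1-\varepsilon}$ distances. That proof uses compactness and gives no rate.

### New results

**Theorem 1.** *There is an absolute constant $C$ such that, if $\mathbb F$ has characteristic zero and $A$ is not contained in an isotropic line, then*
$$\Delta_{\rm pin}(A)\ge N e^{-C\sqrt{\log N}}.$$
*If $\mathbb F=\mathbb R$, then all but at most $1+Ne^{-C\sqrt{\log N}}$ points of $A$ determine at least $Ne^{-2C\sqrt{\log N}}$ distances each.*

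**Theorem 2.** *If $\mathbb F$ has odd characteristic $p$ and $A$ is not contained in an isotropic line, then*
$$\Delta_{\rm pin}(A)\gg\min\left\{\frac{N^{5/6}}{\log N},\ \frac{N^{2/3}p^{1/6}}{\log N},\ p\right\}.$$
*In particular, $\Delta_{\rm pin}(A)\gg N^{5/6}/\log N$ when $N\le p$.*

Together these improve the main theorem of [LP] over every field and throughout its range. Theorem 2 beats $N^{4/5}$ by a power of $N$ whenever $N\le p^{5/4-\varepsilon}$. We do not reach Erdős's conjectured bound, or exponent $1$ in positive characteristic.

### Methods and credit

The proof of Theorem 1 is self-contained, but it takes several ideas from [O]:

- factoring the distance and applying the product formula;
- expressing logarithms as overlaps in cells;
- testing these overlaps against the squared discrepancy of a distance fibre;
- controlling small cells in one coordinate by means of the other.

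There are two new ingredients. An exact identity for trimmed means, based on the inversion invariance of a measure on discs, replaces the limiting arguments. An extremal choice of $A$ then gives a descent: a set with average fibre size $k$ has a subset, smaller by a factor $\gg k$, whose average fibre size is still $\gg k$.

Theorem 2 combines existing tools. We insert the recent incidence theorems of [Lew] and [PSTX] into the bisector method of [LP] and [MPPRS].

## 2. Preliminaries

After extending the field and changing coordinates, the distance becomes
$$q(a,b)=(a_1-b_1)(a_2-b_2).$$
The isotropic lines are the *columns* $x_1=\text{const}$ and the *rows* $x_2=\text{const}$. A pair $(a,b)$ is *null* if $q(a,b)=0$, which includes the case $a=b$. A *circle* is a set $\{x:q(o,x)=r\}$ with $r\ne0$. We use two elementary facts.

**(G1)** The function $q(a,\cdot)$ is injective on each isotropic line not containing $a$.

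**(G2)** A circle meets each isotropic line in at most one point. It meets any line, or any other circle, in at most two points.

We may assume that the coordinates lie in a number field or a finite field. To see this, take the algebra generated over the prime field by the coordinates and by the inverses of all nonzero elements $a_j-b_j$ and $q(a,b)-q(c,d)$, for $a,b,c,d\in A$. By the Nullstellensatz, its quotient by a maximal ideal is a finite extension of the prime field. The quotient map preserves all equalities and non-equalities between corresponding coordinates and between distances.

## 3. Characteristic zero

A *fibre* of $A$ is a pair $(a,S)$, where $a\in A$ and $S=\{b\in A:q(a,b)=r\}$ is nonempty, with $r\neq0$. Let $\Phi(A)$ be the number of fibres, and let $P(A)$ be the number of non-null ordered pairs. Thus $P(A)/\Phi(A)$ is the average fibre size.

**Proposition 3 (descent).** *There is an absolute constant $C_0>1$ with the following property. Let $K$ be a number field and let $A\subset K^2$ be finite, with $P(A)>0$. Suppose that $k=P(A)/\Phi(A)\ge C_0$, and that $P(B)\le k\Phi(B)$ for every $B\subset A$. Then some $D\subset A$ satisfies*
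$$|D|\le C_0|A|/k,\qquad P(D)>(k/C_0)\,\Phi(D).$$

**Proof of Theorem 1, given Proposition 3.** We claim that
$$P(A)\ge C_0^j\Phi(A)>0\quad\Longrightarrow\quad |A|\ge C_0^{j(j-1)/2}.$$
This is trivial for $j=0$. For $j\ge1$, apply the proposition to a subset of $A$ maximizing $P/\Phi$. We obtain $D$ with $P(D)\ge C_0^{j-1}\Phi(D)>0$ and $|A|\ge C_0^{j-1}|D|$, and the claim follows by induction. Hence every set of $N\ge2$ points satisfies
$$\Phi(A)\ge P(A)e^{-C\sqrt{\log N}}.\tag{1}$$

If an isotropic line contains at least $N/4$ points of $A$, then (G1) gives $\Delta_{\rm pin}(A)\ge N/4$. Otherwise $P(A)\ge N^2/2$, and we use (1) with $\Delta_{\rm pin}(A)\ge\Phi(A)/N$. Enlarging $C$ gives the first assertion.

For the second, let $B$ be the set of exceptional points. Over $\mathbb R$ we have $P(B)=|B|(|B|-1)$, while $\Phi(B)\le |B|Ne^{-2C\sqrt{\log N}}$. Apply (1) to $B$. ∎

The rest of this section proves Proposition 3. We put $N=|A|$ and assume that $k$ exceeds a sufficiently large absolute constant. Sums over $(a,S)$ run over the fibres of $A$.

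### 3.1. Consequences of extremality

For every $B\subset A$,
$$\#\{(a,S):a\in B\text{ or }S\subset B\}=\Phi(A)-\Phi(A\setminus B)\le\frac{P(A)-P(A\setminus B)}k\le\frac{2N|B|}k.\tag{2}$$
In particular, each $a$ has at most $2N/k$ fibres. Since $k\le N$, (G1) shows that each isotropic line contains at most $2N/k+1\le3N/k$ points of $A$. Therefore
$$\#\{b\in A:q(a,b)=0\}\le 6N/k\qquad(a\in A).\tag{3}$$

Let $\mu$ and $\mu_S$ be the uniform probability measures on $A$ and $S$. Let $\beta$ be the uniform probability measure on the non-null pairs. By (3), $P(A)\ge N^2/2$, so $\beta\le2\mu\otimes\mu$.

### 3.2. Heights

Normalize the absolute values of $K$ so that each archimedean one is the usual modulus under an embedding in $\mathbb C$. The product formula gives weights $\sigma_v>0$ with $\sum_v\sigma_v\log|x|_v=0$ for $x\in K^\times$.

We restrict $v$ to a finite set containing the archimedean places and every place at which some nonzero coordinate difference is not a unit. Put $\epsilon_v=\log2$ at archimedean places and $\epsilon_v=0$ at the others.

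For $j=1,2$, define
$$d_{v,j}(a,b)=-\log|a_j-b_j|_v-m_{v,j}\in\mathbb R\cup\{+\infty\}.$$
Here the real number $m_{v,j}$ is chosen so that $0$ is a median of $d_{v,j}$ under $\mu\otimes\mu$, which is possible by (3). The triangle inequality gives
$$d_{v,j}(a,b)\ge\min\{d_{v,j}(a,c),d_{v,j}(b,c)\}-\epsilon_v.\tag{4}$$

Set
$$h_{v,j}(a)=\epsilon_v+\frac2N\sum_{c:\,q(a,c)\ne0}|d_{v,j}(a,c)|,\qquad h(a)=\sum_{v,j}\sigma_vh_{v,j}(a),\qquad H=\frac1N\sum_a h(a).$$
There is an archimedean place, so $H>0$. For any $a,b\in A$, at least $N/2$ points $c$ are non-null to both. Averaging (4) over these points gives
$$-d_{v,j}(a,b)\le h_{v,j}(a)+h_{v,j}(b).\tag{5}$$

By the product formula, $\sum_{v,j}\sigma_vd_{v,j}(a,b)$ has the same value for all non-null pairs. Averaging over $\beta$ shows that this value is at most $H$. Using $|x|=x+2(-x)_+$ and (5), we obtain
$$\sum_{v,j}\sigma_v|d_{v,j}(a,b)|\le H+2h(a)+2h(b)\qquad\text{if }q(a,b)\ne0.\tag{6}$$

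Put $Z_v=d_{v,1}+d_{v,2}$. This depends only on $q(a,b)$, so it has a constant value $Z_v(a,S)$ on each fibre. We claim that
$$\sum_{(a,S)}\Big(h(a)+\sum_v\sigma_v|Z_v(a,S)|\Big)\ll \frac{HN^2}k.\tag{7}$$
Apply (2) to $B=\{h>t\}$ and integrate over $t>0$. This bounds both $\sum_{(a,S)}h(a)$ and $\sum_{(a,S)}\min_Sh$ by $2HN^2/k$. Now (7) follows from $\Phi(A)\le N^2/k$ and from (6), applied with $b\in S$ minimizing $h$.

### 3.3. Cells

At an archimedean place, give the discs $\{x\in\mathbb C:|x-\zeta|\le\rho\}$ the measure $d^2\zeta\,d\rho/(\pi\rho^3)$. At any other place, take counting measure on the distinct closed balls of radius $\rho$ in $K$, and integrate against $d\rho/\rho$ over $\rho>0$.

A *cell* consists of a place $v$, an index $j$, and such a disc or ball with its radius. Let $\nu$ be the sum of these measures over $v$ and $j$, with weights $\sigma_v$. We also write a cell as the set $D$ of points of $A$ whose $j$th coordinate lies in the disc.

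We now parametrize the cells containing a given point $a$. At an archimedean place, write $\zeta=a_j+\rho u$. The measure becomes $d\rho/\rho$ times the uniform probability measure on $|u|<1$.

The disc contains $a_j+y$ exactly when $\rho\ge g_u(y)$. Here $g_u(0)=0$, and for $y\ne0$ the number $g_u(y)$ is the unique positive root $\rho$ of
$$|y|^2-2\rho\operatorname{Re}(\bar uy)-\rho^2(1-|u|^2)=0.$$
Substitution shows that $1/(\rho(1-|u|^2))$ is the corresponding root for $1/y$ and $-\bar u$. Rotating and scaling, we get, for $r,y\ne0$,
$$g_u(y)\,g_{u'}(r/y)=\frac{|r|}{1-|u|^2},\qquad u'=-\bar u\,\frac r{|r|}.\tag{8}$$
For fixed $r$, the map $u\mapsto u'$ preserves the uniform measure. Also, $|y|/2\le g_u(y)\le|y|/(1-|u|)$. Put $e_u=\log(2/(1-|u|))$.

At a non-archimedean place, set $u=u'=0$, $g_0(y)=|y|_v$ and $e_u=0$. The product identity in (8) still holds.

At every place, define
$$X_{v,j,u}(a,b)=-\log g_u(b_j-a_j)-m_{v,j}.$$
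The $(v,j)$-cells containing $a$ are then the sets
$$\{b\in A:X_{v,j,u}(a,b)\ge s\},\qquad s=-\log\rho-m_{v,j},\tag{9}$$
and integration over them is $\sigma_v\mathbb E_u\int_{\mathbb R}ds$. We have
$$d_{v,j}-e_u\le X_{v,j,u}\le d_{v,j}+e_u,\qquad \mathbb E_ue_u\ll\epsilon_v.\tag{10}$$
By homogeneity and rotation invariance, $\mathbb E_uX_{v,j,u}=d_{v,j}+c_v$ for a constant $c_v$.

**Lemma 4.**

(a) *The cells $D\ne A$ containing a non-null pair have finite total measure, and*
$$\int_{\mu(D)\ge12/k}\mu(D)^2(1-\mu(D))\,d\nu\ll H.$$

(b) *If $\omega$ is a signed measure on the non-null pairs with total mass zero, then $\int\omega(D\times D)\,d\nu=0$.*

*Proof.* Let $(a,b)$ be non-null and let $c\in A$. By (9), (10), (5) and (6),
$$\nu\{D:a,b\in D,\ c\notin D\}=\sum_{v,j}\sigma_v\mathbb E_u\big(X_{v,j,u}(a,b)-X_{v,j,u}(a,c)\big)_+\ll H+h(a)+h(b)+h(c).$$
This proves finiteness. Averaging gives $\int\beta(D^2)(1-\mu(D))\,d\nu\ll H$. If $\mu(D)\ge12/k$, then (3) gives $\beta(D^2)\ge\mu(D)^2/2$. This proves (a).

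By (a), the integral in (b) converges absolutely. The cells with $s\ge-R$ containing a non-null pair $(a,b)$ have measure
$$\sum_{v,j}\sigma_v\mathbb E_u(X_{v,j,u}(a,b)+R)_+=\sum_{v,j}\sigma_v\big(R+c_v+d_{v,j}(a,b)\big)+o(1)$$
as $R\to\infty$. By the product formula, the main term is independent of the pair. Sum against $\omega$ and let $R\to\infty$. ∎

### 3.4. The distances from a pin vary in size

**Lemma 5.** *For any functions $f_v:A\to\mathbb R$,*
$$HN^2\ll\sum_{(a,S)}|S|\sum_v\sigma_v|Z_v(a,S)-f_v(a)|.$$

*Proof.* Fix $v$ and drop it from the notation. Let $n_0=10^5$. For a tuple $x_1,\dots,x_{n_0}\in A$ of pairwise non-null points, let $\operatorname{osc}$ denote the maximum minus the minimum over pairs of distinct entries. Put $w=\operatorname{osc}Z$. We first show that
$$\operatorname{osc}d_j+\epsilon\le7w\qquad(j=1,2).\tag{11}$$

Suppose that three entries satisfy $d_1(a,b)>d_1(a,c)+w+2\epsilon$. By (4), $d_1(b,c)\le d_1(a,c)+\epsilon$. So $d_1(a,b)$ exceeds both $d_1(a,c)$ and $d_1(b,c)$ by more than $w+\epsilon$. Then $d_2(a,b)$ is below both $d_2(a,c)$ and $d_2(b,c)$ by more than $\epsilon$, contradicting (4).

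Thus the values of $d_1$ on two pairs sharing a point differ by at most $w+2\epsilon$, and likewise for $d_2$. Hence $\operatorname{osc}d_j\le2w+4\epsilon$. This proves (11) if $\epsilon=0$.

At an archimedean place, $w\le1$ would give $10^5$ distinct points in $\mathbb C$ whose mutual distances are within a factor $16e^2<119$ of each other. Disc packing allows at most $239^2<10^5$ such points. So $w>1>\epsilon$, and (11) follows again.

Now choose the entries independently according to $\mu$. Let $G$ be the event that they are pairwise non-null. Condition on a non-null value of $(x_1,x_2)$. By (3), $G$ has probability at least $3/4$. Since $0$ is a median, with probability at least $1/2$ the value $d_j(x_3,x_4)$ lies weakly on the opposite side of $0$ from $d_j(x_1,x_2)$. Therefore
$$\mathbb E\,\mathbf 1_G(\operatorname{osc}d_j+\epsilon)\ge\frac1{4N^2}\sum_{q(a,b)\ne0}(|d_j(a,b)|+\epsilon)\ge\frac1{8N}\sum_ah_j(a).$$

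On the other hand, $Z$ is symmetric, so $w\le4\max_{i\ne l}|Z(x_i,x_l)-f(x_i)|$ on $G$. Hence
$$\mathbb E\,\mathbf 1_Gw\le\frac{4n_0^2}{N^2}\sum_{q(a,b)\ne0}|Z(a,b)-f(a)|.$$
Combine these bounds with (11), and sum over $v,j$ with weights $\sigma_v$. ∎

### 3.5. Large fibres are not equidistributed

Call a fibre *large* if $|S|\ge\delta k$, where $\delta>0$ is an absolute constant fixed in the next proof. Write
$$\mathbb E^*(\cdot)=N^{-2}\sum_{(a,S)\text{ large}}|S|\,(\cdot).$$
The fibres at a given pin are disjoint, so $\mathbb E^*1\le1$ and $\mathbb E^*\mu_S\le\mu$. Define
$$V(D)=\mathbb E^*\Big[(\mu_S(D)-\mu(D))^2\,\mathbf 1_{\max(\mu_S(D),\,\mu(D))\ge1/4}\Big].$$

**Lemma 6.** *For a suitable absolute $\delta>0$, we have $\int V\,d\nu\gg H$.*

*Proof.* Let $\psi$ equal $0$ on $[0,1/4]$, equal $1$ on $[3/4,1]$, and be linear in between. For a probability measure $\lambda$ on $A$ and a function $X:A\to\mathbb R\cup\{+\infty\}$ with $\lambda(X=\infty)<1/4$, define the trimmed mean
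$$\tau_\lambda(X)=\int_{\mathbb R}\big[\psi(\lambda(X\ge s))-\mathbf 1_{s<0}\big]\,ds.$$
Since $\psi(1-x)=1-\psi(x)$, we have $\tau_\lambda(c-X)=c-\tau_\lambda(X)$ for constant $c$, whenever $X$ is finite on the support of $\lambda$.

Let $(a,S)$ be a fibre with distance $r$. By (8), for every $b\in S$,
$$X_{v,1,u}(a,b)+X_{v,2,u'}(a,b)=Z_v(a,S)+\log(1-|u|^2).$$
Take trimmed means and average over $u$. With $\kappa_v=\mathbb E_u\log(1-|u|^2)=O(\epsilon_v)$, we get the exact identity
$$Z_v(a,S)=\sum_j\mathbb E_u\tau_{\mu_S}(X_{v,j,u}(a,\cdot))-\kappa_v.$$
Define $f_v(a)$ by the same expression with $\mu$ in place of $\mu_S$. By (9),
$$\sum_v\sigma_v|Z_v(a,S)-f_v(a)|\le\int|\psi(\mu_S(D))-\psi(\mu(D))|\,d\nu.\tag{12}$$

By Markov's inequality and (3), $|d_{v,j}(a,\cdot)|\le4h_{v,j}(a)$ outside a set of $\mu$-measure at most $1/4$. Thus $|\tau_\mu(X_{v,j,u}(a,\cdot))|\le4h_{v,j}(a)+e_u$, and so $\sum_v\sigma_v|f_v(a)|\ll h(a)$.

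By (7), the fibres with $|S|<\delta k$ therefore contribute $O(\delta HN^2)$ to the sum in Lemma 5. Fix $\delta$ small enough to absorb this contribution. Then (12) gives
$$H\ll\int\mathbb E^*|\psi(\mu_S(D))-\psi(\mu(D))|\,d\nu.\tag{13}$$

For $x,y\in[0,1]$ and $0<t\le1$, we have
$$|\psi(x)-\psi(y)|\le t\,\mathbf 1_{1/8\le y\le7/8}+64t^{-1}(x-y)^2\,\mathbf 1_{\max(x,y)\ge1/4}.$$
Indeed, the left side vanishes if $\max(x,y)<1/4$. If $y\in[1/8,7/8]$, use $2|x-y|\le t+(x-y)^2/t$. For other $y$, the left side vanishes unless $|x-y|\ge1/8$.

By Lemma 4(a), the right side of (13) is thus at most $O(tH)+64t^{-1}\int V\,d\nu$. Take $t$ to be a small absolute constant. ∎

### 3.6. Small cells contain many pairs

Put $\eta=C_1/k$, where $C_1\ge12$ is an absolute constant fixed in the next proof. We take $k$ large enough that $\eta\le1/8$ and $\delta k\ge8$. Call a cell *small* if $\mu(D)\le\eta$.

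**Lemma 7.** *For a suitable absolute $C_1$, we have $\int_{\rm small}P(D)\,d\nu\gg HN^2$.*

*Proof.* Let $\omega_0=\mathbb E^*[(\mu_S-\mu)\otimes(\mu_S-\mu)]$, and let $\theta$ be its restriction to the null pairs. The signed measure
$$\omega=\omega_0-\theta+\theta(A^2)\beta$$
is supported on non-null pairs and has total mass zero.

For any $b\in A$, the points null to $b$ have $\mu$-measure at most $6/k$. By (G2), they have $\mu_S$-measure at most $2/(\delta k)$ for each large fibre. Expanding $\omega_0$ and using $\mathbb E^*\mu_S\le\mu$, we see that both marginals of $|\theta|$ are at most $O(1/k)\,\mu$.

Consider the difference
$$\omega(D^2)-\omega_0(D^2)=\theta(A^2)\beta(D^2)-\theta(D^2)=\theta(A^2\setminus D^2)-\theta(A^2)\beta(A^2\setminus D^2).$$
The middle expression is $O(\mu(D)/k)$, and the last is $O((1-\mu(D))/k)$. Also $\omega_0(D^2)\ge V(D)$. So if $D$ is not small, then
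$$\omega(D^2)\ge V(D)-O(C_1^{-1})\,\mu(D)^2(1-\mu(D)).\tag{14}$$

Now let $D$ be small, and write $x=\mu_S(D)$. By (G2), the non-null pairs in $D^2$ have $\mu_S\otimes\mu_S$-measure $x(x-1/|S|)$. This is nonnegative, and for a large fibre it is at least $x^2/2$ when $x\ge1/4$. Since $\mu(D)\le1/8$, applying $\mathbb E^*$ gives at least $V(D)/2$.

On the non-null pairs in $D^2$, the two cross terms of $\omega_0$ subtract at most $2P(D)/N^2\le2\beta(D^2)$. The $\mu\otimes\mu$ term is nonnegative. Finally, $|\theta(A^2)|\le1$ for large $k$. Hence, for small $D$,
$$\omega(D^2)\ge\tfrac12V(D)-3\beta(D^2).\tag{15}$$

Integrating (14) and (15) and using Lemma 4, we obtain
$$3\int_{\rm small}\beta(D^2)\,d\nu\ge\frac12\int V\,d\nu-O(H/C_1).$$
The implied constants here and in Lemma 6 do not depend on $C_1$. So the right side is $\gg H$ once $C_1$ is large enough. Multiply by $P(A)\ge N^2/2$. ∎

### 3.7. Small cells contain few fibres

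**Lemma 8.** *We have $\int_{\rm small}\Phi(D)\,d\nu\ll HN^2/k$.*

*Proof.* The number $\Phi(D)$ counts the fibres $(a,S)$ of $A$ with $a\in D$ and $S\cap D\ne\emptyset$. Fix $v$ and $j$, write $d=d_{v,j}$, and let $j'$ be the other index.

Let $t(a)$ be the largest real number with $\mu\{b:d(a,b)\ge t(a)\}>\eta$. It exists by (3), and $\mu\{b:d(a,b)>t(a)\}\le\eta$. At least $N/2$ points $c$ are non-null to $a$ and satisfy $d(a,c)\le t(a)$. Hence
$$-t(a)\le h_{v,j}(a).\tag{16}$$

Say that $b$ is *near* $a$ if $d(a,b)>t(a)+\epsilon_v$. A given $b$ is near at most $\eta N$ points $a$. Indeed, choose $a_0$ among these points minimizing $d(a_0,b)$. By (4), each of them satisfies $d(a_0,a)\ge d(a_0,b)-\epsilon_v>t(a_0)$.

Fix a fibre $(a,S)$, and let $b^*\in S$ maximize $d(a,\cdot)$. If the cell (9) is small and meets $S$, then (10) gives
$$t(a)-e_u<s\le d(a,b^*)+e_u.$$
These cells therefore have measure at most $\sigma_v[(d(a,b^*)-t(a))_++O(\epsilon_v)]$.

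If $b^*$ is not near $a$, the bracket is $O(\epsilon_v)$. If it is near $a$, use (16) and the following consequence of (5):
$$d(a,b^*)=Z_v(a,S)-d_{v,j'}(a,b^*)\le|Z_v(a,S)|+h_{v,j'}(a)+h_{v,j'}(b^*).$$
In either case, the bracket is at most
$$|Z_v(a,S)|+O\big(h_{v,1}(a)+h_{v,2}(a)\big)+\sum_{b\in S,\ b\text{ near }a}h_{v,j'}(b).$$
Sum over all fibres, and over $v,j$ with weights $\sigma_v$. By (7), the first two terms contribute $O(HN^2/k)$. The last contributes at most $\eta N\sum_bh(b)=C_1HN^2/k$. ∎

**Proof of Proposition 3.** Since $H>0$, Lemmas 7 and 8 show that
$$\int_{\rm small}\big(P(D)-(k/C_0)\Phi(D)\big)\,d\nu>0$$
for a sufficiently large absolute $C_0\ge C_1$. So the integrand is positive for some small cell $D$, and this cell has $|D|\le C_1N/k$. ∎

## 4. Positive characteristic

By Section 2 we may work over $\overline{\mathbb F}_p$. We use four known theorems. For a family of lines, $R_j$ denotes the number of points lying on at least $j$ of them.

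**(I1)** [Lew, Theorem 1]. Any $m$ points and $L$ lines in the plane have $O((mL)^{2/3}+m+L+mL/p)$ incidences.

**(I2)** [R]. If $m\ll p^2$, then $m$ points and $m$ planes in three-space have $O(m^{3/2}+tm)$ incidences, provided that no line contains more than $t$ of the points.

**(I3)** [PSTX, Theorem 1.4]. For $L<p^2/6$ lines in three-space, with at most $s$ in any plane, $R_j\ll(L^{3/2}+Ls)/j^2+L/j$ for every $j\ge3$.

**(I4)** [K, Corollary 40]. For $L<p^2/6$ lines in three-space, with at most $2\sqrt L$ in any plane and at most $4\sqrt L$ in any quadric, $R_2\ll L^{3/2}$.

### 4.1. Reductions

Write $\Delta=\Delta_{\rm pin}(A)$. We may assume $N\le p^{4/3}$. Otherwise, pass to a subset of size $\lfloor p^{4/3}\rfloor$ containing a non-null pair, for which the claimed bound is already $\gg p$.

As in [PSTX], sort the columns of $A$ dyadically by size. This gives $B\subset A$, with $n=|B|\gg N/\log N$, whose nonempty columns all have size in some interval $[M,2M)$. Each row of $B$ then has at most $n/M$ points. If $M_1$ and $M_2$ are the largest column and row sizes of $B$, we get
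$$M_1M_2\le2n,\qquad \min(M_1,M_2)\le\sqrt{2n}.\tag{17}$$
The same holds for any union of columns of $B$, with $n$ replaced by its size.

By (G1), $M_1,M_2\le\Delta$. We may assume $\Delta\le\min(n/4,p/24)$, since otherwise the theorem holds.

For $r\ne0$, let $m_r=\#\{(a,b)\in B^2:q(a,b)=r\}$. By (G2), the graph of these pairs contains no $K_{2,3}$. Hence $m_r\ll n^{3/2}\le p^2$.

### 4.2. Distance energy

The next lemma is the Elekes–Sharir and Guth–Katz argument [GK], with a reflected family of lines as in [PSTX].

**Lemma 9.** $\displaystyle\sum_{r\ne0}m_r^2\ll(n^3+n^4/p)\log n$.

*Proof.* First suppose that $n\le p/3$. Consider the $n^2$ distinct lines
$$\ell_{ab}=\{(u,\ b_1-ua_2,\ ub_2-a_1):u\in\overline{\mathbb F}_p\},\qquad a,b\in B.$$
If $q(a,a')=q(b,b')\ne0$, then $\ell_{ab}$ and $\ell_{a'b'}$ meet at $u=(b_1-b_1')/(a_2-a_2')\ne0$. A point with $u\ne0$ lies on at most $n$ of the lines, because $a$ then determines $b$.

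The plane $\alpha X_1+\beta X_2+\gamma X_3+\delta=0$ contains $\ell_{ab}$ exactly when
$$\alpha-\beta a_2+\gamma b_2=0,\qquad \delta+\beta b_1-\gamma a_1=0.$$
If $\beta\gamma\ne0$, then $a$ determines $b$. Otherwise there are at most $M_1M_2$ solutions. So each plane contains at most $2n$ of the lines.

The lines of an irreducible quadric form at most two irreducible conics in Plücker space. Up to sign, the Plücker coordinates of $\ell_{ab}$ include $1,a_1,a_2$. On each conic, therefore, $a$ is either constant or takes each value at most twice. In both cases the conic accounts for at most $2n$ of our lines. Thus every quadric, reducible or not, contains at most $4n$ of them.

By (I3) and (I4), $R_j\ll n^3/j^2$ for $2\le j\le n$. Hence $\sum m_r^2\ll\sum_{j=2}^njR_j\ll n^3\log n$.

If $n>p/3$, group the columns into $O(n/p)$ parts of size at most $p/12$. Every quadruple lies in a union of at most four parts. Applying the first case to each such union gives the bound $O((n/p)^4p^3\log n)$. ∎

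### 4.3. Bisector energy

The reflection in the non-isotropic line $x_1=ux_2+s$ is
$$(x_1,x_2)\mapsto(ux_2+s,\ (x_1-s)/u).$$
It preserves $q$ and exchanges rows with columns. Each non-null pair $(b,c)$ is exchanged by exactly one reflection, whose parameter $u$ satisfies
$$b_1-c_1+u(b_2-c_2)=0.\tag{18}$$
Its axis is the bisector $\{x:q(x,b)=q(x,c)\}$.

Let $\Gamma$ be the family of circles and non-isotropic lines containing more than $3\sqrt n$ points of $B$. Any two share at most two points, so any $t$ of them cover at least $3t\sqrt n-t(t-1)$ points. It follows that
$$|\Gamma|\le\sqrt n,\qquad\sum_{\gamma\in\Gamma}|B\cap\gamma|\le n+|\Gamma|^2\le2n.\tag{19}$$

Call a non-null ordered pair in $B^2$ *free* if no member of $\Gamma$ contains both its points. Let $w(\ell)$ be the number of free pairs with bisector $\ell$. The next lemma follows the point–plane method of [MPPRS].

**Lemma 10.** $\displaystyle\sum_\ell w(\ell)^2\ll Q:=(n^{5/2}+n^3p^{-1/2})(\log n)^{1/2}$.

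*Proof.* We count pairs of free pairs $(b,c),(b',c')$ with the same reflection.

Suppose first that $(b,b')$ is null. If $b'$ is in the column of $b$, then $c'$ is in the row of $c$, and similarly with rows and columns exchanged. By (17), there are $O(n^{5/2})$ such quadruples.

Now fix $r\ne0$ and suppose that $q(b,b')=q(c,c')=r$. Write $b'-b=(x,r/x)$ and $c'-c=(y,r/y)$. The reflection has $u=xy/r$. So (18) says that the point $\mathbf p=(b_1,x,xb_2)$ lies on the plane
$$\Pi:\quad rX_1-yc_2X_2+yX_3=rc_1.$$
The segments of length $r$ in $B$ give $m_r$ distinct points and $m_r$ distinct planes.

We claim that, for each incidence being counted, a line $\lambda$ with $\mathbf p\in\lambda\subset\Pi$ contains at most $3\sqrt n$ of these points.

If $X_2$ is constant on $\lambda$, the segments represented on $\lambda$ have distinct first endpoints. These lie on the non-isotropic line $\{z:r(z_1-c_1)+xy(z_2-c_2)=0\}$, which contains $b$ and $c$. The claim follows because $(b,c)$ is free.

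Otherwise, write $\lambda=\{(o_1+\alpha t,\ t,\ \gamma+o_2t)\}$ and $o=(o_1,o_2)$. The segment with parameter $t\ne0$ has endpoints
$$o+(\alpha t,\ \gamma/t),\qquad o+((\alpha+1)t,\ (\gamma+r)/t).$$
The inclusion $\lambda\subset\Pi$ gives $c=o+(y\gamma/r,\ r\alpha/y)$. Consequently
$$q(o,b)=q(o,c)=\alpha\gamma,\qquad q(o,b')=q(o,c')=(\alpha+1)(\gamma+r).$$
If $\alpha\gamma\ne0$, the first endpoints are distinct points of a circle through the free pair $(b,c)$, and the claim follows. If $(\alpha+1)(\gamma+r)\ne0$, use the second endpoints and $(b',c')$ instead. If both products vanish, then $(\alpha,\gamma)$ is $(0,-r)$ or $(-1,0)$. One endpoint then moves injectively along a row and the other along a column, so (17) applies. This proves the claim.

Repeatedly remove the points of any line containing more than $\max(3\sqrt n,\sqrt{m_r})$ remaining points. At most $\sqrt{m_r}$ lines are used. By the claim, a plane containing such a line has no counted incidence on it, and any other plane has at most one. The removed points therefore contribute at most $m_r^{3/2}$ incidences. By (I2), the remaining points contribute $O(m_r^{3/2}+\sqrt n\,m_r)$.

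Sum over $r$. Since $\sum m_r\le n^2$, Cauchy–Schwarz gives
$$\sum_\ell w(\ell)^2\ll n^{5/2}+n\Big(\sum_{r\neq0}m_r^2\Big)^{1/2}.$$
Now apply Lemma 9. ∎

### 4.4. Proof of Theorem 2

Let $B'$ consist of the points of $B$ that are not centres of circles in $\Gamma$. Since $n\ge4$, (19) gives $|B'|\ge n/2$. Put
$$T=\#\{(a,b,c)\in B'\times B\times B:q(a,b)=q(a,c)\ne0\}.$$
Each $a\in B'$ is non-null to at least $n-M_1-M_2\ge n/2$ points of $B$. By Cauchy–Schwarz,
$$T\ge\frac{n^3}{8\Delta}.\tag{20}$$

Triples with $b=c$ contribute at most $n^2$. In every other triple, $(b,c)$ is non-null by (G2). If $b\ne c$ lie on some $\gamma\in\Gamma$, then $a$, $\gamma$ and $b$ determine $c$, again by (G2). By (19), these triples contribute at most $2n^2$.

In the remaining triples, $(b,c)$ is free and $a$ lies on its bisector. With $\mathcal L_t=\{\ell:w(\ell)\ge t\}$, and with $I$ counting incidences, we obtain
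$$T\le3n^2+\sum_{t=1}^nI(B,\mathcal L_t).$$
We have $\sum_t|\mathcal L_t|\le n^2$, and Lemma 10 gives $|\mathcal L_t|\ll\min(n^2/t,\ Q/t^2)$. Splitting the sum at $t=Q/n^2$ gives $\sum_t|\mathcal L_t|^{2/3}\ll n^{2/3}Q^{1/3}$. By (I1),
$$T\ll n^{4/3}Q^{1/3}+n^2+n^3/p.$$
Together with (20), this yields
$$\frac1\Delta\ll\big(n^{-5/6}+n^{-2/3}p^{-1/6}\big)(\log n)^{1/6}+\frac1p.$$
Since $n\gg N/\log N$, Theorem 2 follows. ∎
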